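# The Bochner–Riesz and restriction problems on asymptotically conic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a nontrapping asymptotically conic manifold of dimension $n\ge3$, restriction and Bochner–Riesz theorems with the Euclidean exponents are known in the Stein–Tomas range. We show that this range cannot be enlarged on any non-flat asymptotically Euclidean manifold, on any non-Euclidean asymptotically conic manifold of dimension $2,3,5$ or $9$, or when the cross-section at infinity has no open set of $2\pi$-periodic geodesics. For the nontrapping manifolds of dimension $n\geq 3$ among these we solve the Bochner–Riesz problem completely: the means of order $\delta$ are uniformly bounded on $L^p$ if and only if $\delta\ge\frac{n-1}2|\frac1p-\frac12|$ and $\delta>n|\frac1p-\frac12|-\frac12$. With no assumption on the dimension or the cross-section, the Bochner–Riesz conjecture fails on every asymptotically conic manifold other than $\mathbb R^n$.

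Part 1 proves the endpoint estimate and reduces the negative results to resolvent bounds. Part 2 relates these bounds to the rank of the classical scattering map, and proves a rigidity theorem for that rank.

## 1. Introduction

Our purpose is to find the exact range of Bochner–Riesz summability, and of the sphere restriction theorem, on curved spaces which are conic at infinity. For a nonnegative self-adjoint operator $H$, $\delta\ge0$ and $1\le p\le\infty$, put
$$S^\delta_\lambda=(1-H/\lambda^2)_+^\delta,\qquad \alpha=\Big|\frac1p-\frac12\Big|.$$
When $H$ is the Laplacian on $\mathbb R^n$ and $p\neq2$, the Bochner–Riesz conjecture asserts that these means are uniformly bounded on $L^p$ whenever $\delta>\max(0,n\alpha-\frac12)$. The condition is necessary by results of Herz [He] and Fefferman [F1]. For $\alpha\ge\frac1{n+1}$ it is sufficient, by the Stein–Tomas restriction theorem and the argument of [F2]. Much of the later work aims to get beyond this range. Carleson and Sjölin [CS] settled the planar case, Lee [L1] reached $\alpha>\frac1{n+2}$ in all dimensions, and a recent preprint [OA] proves the conjecture for $n=3$.

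With variable coefficients there are local obstructions when $n\geq3$; see Bourgain [Bo], Minicozzi–Sogge [MS] and Dai–Gong–Guo–Zhang [DGGZ]. For Riemannian metrics they occur only well beyond the Stein–Tomas range. Indeed, by Lee [L2] and Guth–Hickman–Iliopoulou [GHI], the relevant local oscillatory integrals obey the Euclidean bounds at least for $\alpha>\frac2{3n+1}$. On surfaces there is no local obstruction, and Jia, Zhang and Zheng [JZZ] have proved the full conjecture on flat two-dimensional cones.

We work on a connected *asymptotically conic* manifold $(M,g)$ of dimension $n\ge2$, in the sense of Melrose [Me]. Thus $M$ is the interior of a compact manifold with boundary $Y\ne\emptyset$, and near $Y$
$$g=dr^2+r^2h(x),\qquad x=1/r,$$
where $h(x)$ is a family of metrics on $Y$, smooth up to $x=0$. We give $Y$ the metric $h(0)$. Throughout, $H=\Delta_g+V\ge0$, where $V$ is real and $x^{-3}V$ is smooth up to $Y$. The Poisson operator $P(\lambda)$ maps $a\in C^\infty(Y)$ to the solution of $(H-\lambda^2)v=0$ whose incoming part is $r^{-(n-1)/2}e^{-i\lambda r}a$. Its adjoint plays the role of restriction to the sphere.

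Suppose that

$$n\ge3,\quad g\text{ is nontrapping},\quad 0\text{ is neither an eigenvalue nor a resonance of }H. \tag{1.1}$$

The last condition is automatic if $V=0$. Under (1.1), Guillarmou, Hassell and Sikora [GHS, Theorem 1.3] proved that the spectral measure $dE_{\sqrt H}(\lambda)=(2\pi)^{-1}P(\lambda)P(\lambda)^*$ satisfies

$$\|dE_{\sqrt H}(\lambda)\|_{p\to p'}\le C\lambda^{2n\alpha-1},\qquad \lambda>0,\quad 1\le p\le p_0:=\tfrac{2(n+1)}{n+3}. \tag{1.2}$$

They deduced that $S_\lambda^\delta$ is uniformly bounded on $L^p$ if $\delta>\max(\frac{n-1}2\alpha,\,n\alpha-\frac12)$ [GHS, Corollary 2.10]. They also obtained

$$\sup_{\lambda>0}\|F(\sqrt H/\lambda)\|_{p\to p}\le C\|F\|_{H^s},\qquad F\text{ even},\ \operatorname{supp}F\subset[-1,1], \tag{1.3}$$

for $s>\max(\frac12+\frac{n-1}2\alpha,\,n\alpha)$. The term $\frac{n-1}2\alpha$ comes only from interpolation with $L^2$. The gap between it and the Euclidean necessary condition is region D in Figure 1 of [GHS], which was left open.

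Our main result is that the interpolated exponent is the true one.

**Theorem 1.1.** *Suppose that $M$ is not isometric to $\mathbb R^n$, and that at least one of the following holds:*

1. *$Y$ has constant curvature $1$ (for example, $M$ is asymptotically Euclidean);*
2. *$n\in\{2,3,5,9\}$;*
3. *the set of $2\pi$-periodic points of the geodesic flow on $S^*Y$ has empty interior.*

*Then, under (1.1), we have the following.*

*(A) The means $S_\lambda^\delta$ are bounded on $L^p(M)$ uniformly in $\lambda>0$ if and only if*
$$\delta\ge\tfrac{n-1}2\,\alpha\qquad\text{and}\qquad\delta>n\alpha-\tfrac12 .$$

*(B) The estimate (1.3) is false for $s<\frac12+\frac{n-1}2\alpha$, and hence throughout the interior of region D.*

*(C) Let $1\le p,q\le2$. The restriction estimate*
$$\|P(\lambda)^*\|_{L^p(M)\to L^q(Y)}\le C\lambda^{n\alpha-1/2},\qquad\lambda>0,$$
*holds if and only if $p\le p_0$.*

*Part (B) and the "only if" statements remain true without (1.1).*

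The proof depends on one geometric invariant. Geodesics arriving from infinity are labelled by $(y,\eta)\in T^*Y$, where $y$ is the direction of arrival and $\eta$ is the impact parameter. Those which escape again do so in a direction $y'(y,\eta)\in Y$. We define the *scattering rank*
$$k(M)=\max\ \operatorname{rank}\frac{\partial y'}{\partial\eta}\in\{0,\dots,n-1\}.$$

**Theorem 1.2.** *On any asymptotically conic manifold, uniform boundedness of $S^\delta_\lambda$ on $L^p$ implies $\delta\ge k(M)\,\alpha/2$.*

Let $\rho$ be the Radon–Hurwitz function: $\rho(k)=8a+2^b$ if $k$ is an odd multiple of $2^{4a+b}$ with $0\le b\le3$.

**Theorem 1.3.** *Let $M$ be any asymptotically conic manifold, and let $k=k(M)$.*

*(A) If $k=0$, then $M$ is isometric to $\mathbb R^n$.*

*(B) If $0<k<n-1$, then $n-k\le\rho(k)$, the geodesic flow on $S^*Y$ has a nonempty open set of $2\pi$-periodic points, and $Y$ does not have constant curvature $1$.*

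Taking $\alpha>0$ small in Theorem 1.2 gives the following.

**Corollary 1.4.** *The Bochner–Riesz conjecture is false on every asymptotically conic manifold of dimension $n\ge2$ that is not isometric to $\mathbb R^n$.*

*Remark 1.5.* Together with [CS] and [OA], the corollary shows that in dimensions two and three the Bochner–Riesz conjecture characterizes Euclidean space among asymptotically conic manifolds. An arbitrarily small, compactly supported, non-flat perturbation of the plane destroys the Carleson–Sjölin theorem: boundedness on $L^4$ then requires $\delta\ge1/8$.

*Remark 1.6.* We know no manifold with $0<k(M)<n-1$, but we have not excluded one when conditions 1–3 all fail. Since $\rho(k)\le2+2\log_2k$, any such manifold has $k(M)\ge n-2-2\log_2n$.

The same construction bears on the uniform Sobolev inequality

$$\|u\|_q\le C\|(\Delta_g-\zeta)u\|_p,\qquad u\in C_c^\infty,\quad\zeta\in\mathbb C,\quad \tfrac1p-\tfrac1q=\tfrac2n . \tag{1.4}$$

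Kenig, Ruiz and Sogge [KRS] proved it on $\mathbb R^n$ for $\frac{2n}{n+3}<p<\frac{2n}{n+1}$. Guillarmou and Hassell [GH] proved it on nontrapping manifolds for $q=p'$. The full Euclidean range does not carry over.

**Proposition 1.7.** *For $n\ge3$ there are nontrapping, compactly supported perturbations of the Euclidean metric, arbitrarily small in $C^\infty$, for which (1.4) fails whenever $p_0<p<\frac{2n}{n+1}$.*

The mechanism behind the negative results is as follows.

- A beam of frequency $\lambda$ and unit width stays collimated over a length $T$ almost as large as $\lambda$. It is a Knapp example at that scale.
- The curved part of $M$ acts as a lens. It spreads the beam in $k$ directions, from volume $T$ to volume $T^{k+1}$.
- The $L^p$ norm therefore changes by a factor $T^{k\alpha}$, whereas summability of order $\delta$ allows only $(\lambda T)^\delta\approx T^{2\delta}$.

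Section 2 proves the endpoint estimate in Theorem 1.1(A). Sections 3–5 prove Theorem 1.2 and the other lower bounds, and Sections 6 and 7 prove Theorem 1.3.

The geometric sections adapt several classical ideas. Section 6 uses the completeness of the rulings of a degenerate Gauss map, due to Chern–Lashof [CL] and Hartman–Nirenberg [HN], and Ferus's use of the Radon–Hurwitz numbers [Fe]; see also [OT]. Section 7 uses the solution of the Blaschke conjecture for spheres, a recovery of asymptotic terms in the spirit of Joshi–Sá Barreto [JS], and the integral geometry of Hopf, Green–Gulliver [GG] and Croke [Cr]. The closest rigidity theorem we know is that of Guillarmou, Mazzucchelli and Tzou [GMT], which assumes fast convergence to the Euclidean metric and the absence of conjugate points. Theorem 1.3(A) assumes neither.

# Part 1. Spectral multipliers

## 2. Restriction estimates imply endpoint Bochner–Riesz estimates

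**Proposition 2.1.** *Assume (1.1). If $p_0<p<2$ and $\delta=\frac{n-1}2\alpha$, then $\sup_{\lambda>0}\|S_\lambda^\delta\|_{p\to p}<\infty$.*

*Proof.* Let $F(\mu)=(1-\mu^2)_+^\delta$. For $|t|\ge1$ we have $\hat F(t)=\sum_\pm e^{\pm i|t|}a_\pm(t)$, where $a_\pm$ are symbols of order $-1-\delta$. A dyadic partition of unity gives $F=\sum_{j\ge0}F_j$, with $F_j$ even and $\hat F_j$ supported in $|t|\le2^{j+1}$, and in $|t|\ge2^{j-1}$ when $j\ge1$. Moreover
$$|F_j(\mu)|\le C_N2^{-j\delta}\big(1+2^j\big||\mu|-1\big|\big)^{-N}.$$

Put $K_j=F_j(\sqrt H/\lambda)$ and $T_j=2^j/\lambda$. By finite propagation speed, the kernel of $K_j$ is supported within distance $2T_j$ of the diagonal. The spectral theorem, and (1.2) applied to $K_j^*K_j$, give

$$\|K_j\|_{2\to2}\le C2^{-j\delta},\qquad\|K_j\|_{p_0\to2}\le C2^{-j\delta}\,2^{-j/2}\lambda^{n/(n+1)}. \tag{2.1}$$

Fix $o\in M$ and write $\langle z\rangle=1+d(o,z)$. Let $B_j=\{\langle z\rangle\le C_0T_j\}$, with $C_0$ large. This set may be empty. We split $K_j=K_j1_{M\setminus B_j}+K_j1_{B_j}$.

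*The part outside $B_j$.* Rescale the metric by $(C_0T_j)^{-2}$. On balls of a fixed radius centred outside $B_j$, the rescaled metric and potential are bounded in $C^\infty$, uniformly in $j$, $\lambda$ and $C_0$. For $j\geq1$ the operator $K_j$ involves the rescaled wave group only at times $\frac1{2C_0}\le|t|\le\frac2{C_0}$. These times are below the injectivity radius once $C_0$ is large.

By the Hadamard parametrix and stationary phase (see [So, Lemma 5.1.3]), the rescaled kernel is
$$2^{-j\delta}\Big(R^{\frac{n-1}2}\sum_\pm e^{\pm iRd(z,z')}b_\pm(z,z')+O(R^{-\infty})\Big),\qquad R=C_02^j .$$
Here $b_\pm$ are bounded in $C^\infty$ and supported where $d(z,z')\approx1/C_0$.

After freezing one coordinate of one of the points, the distance function is a Carleson–Sjölin phase with positive definite curvature. For such phases, the oscillatory integral operator with parameter $R$ has $L^q\to L^q$ norm $O(R^{-n/q+\varepsilon})$ when $q>2(n+2)/n$ ([L2]; see also [GHI, Theorem 1.1]). By duality and bounded overlap,
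$$\|K_j1_{M\setminus B_j}\|_{p_1\to p_1}\le C_\varepsilon2^{-j\delta}\,2^{j(n\alpha_1-1/2+\varepsilon)},\qquad \alpha_1=\tfrac1{p_1}-\tfrac12>\tfrac1{n+2}.$$

Choose $\max(\alpha,\frac1{n+2})<\alpha_1<\frac1{n+1}$. Then $n\alpha_1-\frac12<\frac{n-1}2\alpha_1$. Interpolation with the $L^2$ bound therefore gives $\|K_j1_{M\setminus B_j}\|_{p\to p}\le C2^{-cj}$ with $c>0$, which is summable. The term $j=0$ is bounded by (2.1) and Hölder's inequality on balls of radius $T_0$.

*The part inside $B_j$.* Let $u_j=K_j(1_{B_j}f)$. By (2.1), the linear map $f\mapsto(2^{j\delta}u_j)_j$ sends $L^2$ to $\ell^\infty(L^2)$ with norm $O(1)$. It sends $L^{p_0}$ to $\ell^\infty(L^2)$ with weight $2^{j/2}$, with norm $O(\lambda^{n/(n+1)})$.

Apply real interpolation with parameters $(\theta,p)$, where $\theta=(n+1)\alpha$. Because the two weights differ, the target is $\ell^p(L^2)$ with weight $2^{j\theta/2}$ [BL, Theorem 5.6.1]. Since $\delta+\theta/2=n\alpha$, we obtain

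$$\sum_j\big(T_j^{n\alpha}\|u_j\|_2\big)^p\le C\|f\|_p^p . \tag{2.2}$$

The function $u_j$ is supported where $\langle z\rangle\le C_1T_j$, with $C_1=C_0+2$. For $i\in\mathbb Z$ the annulus $A_i=\{C_1T_{i-1}<\langle z\rangle\le C_1T_i\}$ has volume $O(T_i^n)$. Hölder's inequality gives
$$\Big\|\sum_ju_j\Big\|_{L^p(A_i)}\le C\sum_{j\ge i}2^{-(j-i)n\alpha}\,T_j^{n\alpha}\|u_j\|_2 .$$
Taking the $\ell^p$ norm in $i$ and using (2.2) completes the proof. $\square$

## 3. Bochner–Riesz estimates imply resolvent estimates

The connection between these two kinds of estimate is well known; see for example [KL]. We need the following form.

**Lemma 3.1.** *If $\sup_\lambda\|S_\lambda^\delta\|_{p\to p}<\infty$, then for $u\in C_c^\infty(M)$ and $\operatorname{Im}\zeta>0$,*
$$\|u\|_p\le C\,\frac{|\zeta|^\delta}{(\operatorname{Im}\zeta)^{\delta+1}}\,\|(H-\zeta)u\|_p .$$

*Proof.* For $\mu\ge0$,
$$(\mu-\zeta)^{-1}=(\delta+1)\int_0^\infty(s-\mu)_+^\delta(s-\zeta)^{-\delta-2}\,ds .$$
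Substitute $H$ for $\mu$, and note that $(s-H)_+^\delta=s^\delta S^\delta_{\sqrt s}$. The claim follows from
$$\int_0^\infty s^\delta|s-\zeta|^{-\delta-2}ds\le C|\zeta|^\delta(\operatorname{Im}\zeta)^{-\delta-1}.\qquad\square$$

# Part 2. Scattering on asymptotically conic manifolds

In this part $m=n-1$, and trapping is allowed.

## 4. Geometric preliminaries

The facts in this section are standard; compare [MZ, GLT]. Near infinity, write a unit covector as $\xi\,dr+\eta\cdot dy$. Then $\xi^2+x^2|\eta|^2=1$, where the norm is taken with respect to $h(x)$. If $t$ is arc length and $ds=x^2dt$, the geodesic equations are

$$\frac{dx}{ds}=-\xi,\quad\frac{d\xi}{ds}=x|\eta|^2+\frac{x^2}2\partial_x|\eta|^2,\quad\frac{dy}{ds}=\frac12\partial_\eta|\eta|^2,\quad\frac{d\eta}{ds}=-\frac12\partial_y|\eta|^2 . \tag{4.1}$$

Along a geodesic it follows that

$$\frac{d^2}{dt^2}r^2=2+O(x),\qquad\Big|\frac{d}{dt}|\eta|\Big|\le C|\dot x|\,|\eta| . \tag{4.2}$$

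Fix $r_0$ large. We call $\{r>r_0\}$ the *end* and its complement the *core*. A geodesic with $r(0)\ge r_0$ and $\dot r(0)\ge0$ satisfies $r(t)\ge c(r(0)+t)$ for $t\ge0$, and $|\eta|$ stays comparable to its initial value. A geodesic which does not escape eventually stays in the core.

The system (4.1) is smooth up to $x=0$ and transversal to it. Hence each $(y,\eta)\in T^*Y$ is the limit at $t=-\infty$ of a unique geodesic $\gamma_{y,\eta}$, which we normalize by $t+r\to0$. Let $\mathcal N\subset T^*Y$ be the open set of data for which this geodesic escapes as $t\to+\infty$. Its limit there is denoted $(y',\eta')=S(y,\eta)$. The *scattering map* $S$ is a diffeomorphism onto its image.

Let $\hat y$ be the angular position of the geodesic. On the two tails,

$$\begin{aligned}\hat y&=y+x\eta^\sharp+O(x^2),& t&=-r+O(x)&&(t\to-\infty),\\ \hat y&=y'-x\eta'^\sharp+O(x^2),& t&=r+\tau+O(x)&&(t\to+\infty).\end{aligned} \tag{4.3}$$

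Here $O(x^j)$ stands for $x^j$ times a smooth function of $(x,y,\eta)$. The function $\tau\in C^\infty(\mathcal N)$ is the *sojourn time*. We write $\Phi_s$ for the unit speed geodesic flow of $Y$, extended homogeneously to $T^*Y\setminus0$.

**Lemma 4.1.**

*(a) $d\tau=\eta'\cdot dy'-\eta\cdot dy$.*

*(b) If a sequence in $\mathcal N$ converges in $T^*Y$ and $\tau$ is bounded on it, then its limit lies in $\mathcal N$.*

*(c) If $|\eta|$ is large, then $(y,\eta)\in\mathcal N$ and $r\ge c|\eta|$ along $\gamma_{y,\eta}$. If $b\to\infty$, $\eta_b/b\to\nu\ne0$ and $(y_b',\eta_b')=S(y,\eta_b)$, then $(y'_b,\eta'_b/b)\to\Phi_\pi(y,\nu)$.*

*Proof.* For (a), apply the first variation formula to the segment between the two crossings of $r=R$, and let $R\to\infty$.

For (b), the time spent in the core is at most $\tau+2r_0$. That time would tend to infinity if the limiting geodesic did not escape.

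For (c), replace $(x,\eta,s)$ by $(bx,\eta/b,bs)$ in (4.1). The resulting system is smooth in $1/b$, and at $1/b=0$ it is the geodesic system of the exact cone. There the rescaled variable $x$ equals $\sin(|\nu|s)/|\nu|$. It returns transversally to zero when the angular variable has travelled distance $\pi$. Smooth dependence on parameters proves the claim. It also shows that the rescaled geodesics converge to a geodesic of the cone. $\square$

## 5. Collimated beams

### 5.1. Construction

Let $k=k(M)$, and fix $(y,\eta_0)\in\mathcal N$ at which $\partial y'/\partial\eta$ has rank $k$. Let $D$ be a small ball about $\eta_0$, and put
$$\Gamma(t,\eta)=\gamma_{y,\eta}(t),\qquad t\in\mathbb R,\ \eta\in D.$$
The products $\langle\partial_\eta\Gamma,\partial_t\Gamma\rangle$ are independent of $t$, and they tend to zero as $t\to-\infty$ by (4.3). Thus $\Gamma^*g=dt^2+G(t,\eta)$. Set $J=\sqrt{\det G}$.

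**Lemma 5.1.** *For $D$ small and $t_0$ large, $\Gamma$ is an embedding on each of the sets $\{\pm t\ge t_0\}\times D$. We have $J\approx1$ for $t\le-t_0$, and $J\approx t^k$ for $t\ge t_0$. On both sets the operator $\mathcal L=J^{1/2}HJ^{-1/2}$, written in terms of $\partial_t$ and $\partial_\eta$, has coefficients smooth in $(1/t,\eta)$ up to $1/t=0$.*

*If $k=m$, then for $t\geq t_0$ the same is true of $t^2\mathcal L$, written in terms of $t\partial_t$ and $\partial_\eta$.*

*Proof.* On the incoming tail, (4.3) shows that $(x,(\hat y-y)/x)$ is a smooth function of $(1/t,\eta)$ with invertible differential at $1/t=0$. It also shows that $G$ is smooth and positive definite up to $1/t=0$. This proves the assertions on that tail.

The map $\eta\mapsto y'$ has constant rank $k$ on $D$. Choose coordinates $(v,w)\in\mathbb R^k\times\mathbb R^{m-k}$ on $D$, and $(y_1,y_2)$ on $Y$, in which $y'=(v,0)$. Lemma 4.1(a) reads $d\tau=\eta'_1\cdot dv$, so $\tau$ and $\eta_1'$ depend only on $v$. Since $S$ is an immersion, $\partial\eta_2'/\partial w$ is invertible. By (4.3), $(x,\hat y_1,\hat y_2/x)$ is therefore a smooth function of $(1/t,v,w)$ with invertible differential at $1/t=0$. This gives the embedding on the outgoing tail.

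In the frame $(\partial_r,x\partial_y)$, the vectors $t^{-1}\partial_v\Gamma$ and $\partial_w\Gamma$ are smooth in $(1/t,v,w)$. Their limits are $\partial_vy'$ and $-(\partial_w\eta')^\sharp$. Each of these two families is linearly independent, and they are mutually orthogonal. Hence
$$G=\operatorname{diag}(tI_k,I_{m-k})\;\widetilde G\;\operatorname{diag}(tI_k,I_{m-k}),$$
with $\widetilde G$ smooth and positive definite up to $1/t=0$. The remaining assertions follow from the coordinate formula for $\Delta_g$. $\square$

Let $0\le\kappa\le1$ and $\zeta=\lambda^2+2i\lambda\kappa$. On either tail,

$$(H-\zeta)\big(e^{(i\lambda-\kappa)t}J^{-1/2}b\big)=e^{(i\lambda-\kappa)t}J^{-1/2}\big(-2i\lambda\partial_tb+\mathcal L_\kappa b\big),\qquad\mathcal L_\kappa=e^{\kappa t}\mathcal Le^{-\kappa t}. \tag{5.1}$$

On the incoming tail we take
$$b=\sum_{j=0}^N(i\lambda)^{-j}b_j,\qquad 2\partial_tb_j=\mathcal L_\kappa b_{j-1}.$$
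Here $b_0=b_0(\eta)\in C_c^\infty(D)$ is nonnegative and nonzero, and $b_j(-t_0,\cdot)=0$ for $j\ge1$.

Caustics may occur in the bounded interval between the tails. The lift of $\Gamma$ to $S^*M$ is a simply connected Lagrangian submanifold of $T^*M$, invariant under the geodesic flow, on which the canonical one-form equals $dt$. Maslov's construction [Du, §1] therefore continues the WKB solution across this interval as a Lagrangian distribution, to any prescribed order in $\lambda^{-1}$ and uniformly in $\kappa$. On the outgoing tail the solution again has the form (5.1). Its leading amplitude is $b_0$ times a fourth root of unity, and all its amplitudes are supported over $\operatorname{supp}b_0$.

We continue to solve the transport equations for all larger $t$. Lemma 5.1 and induction on $j$ give, on both tails,

$$|\partial_{t,\eta}^\beta b_j|\le C_{j,\beta}|t|^j . \tag{5.2}$$

Fix a small $\varepsilon>0$ and set
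$$T=\lambda^{1-2\varepsilon},\qquad L=\lambda^{1-\varepsilon},\qquad\kappa=1/T .$$
Let $\chi$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Multiply the incoming part of the solution by $\chi(t/T)$ and the outgoing part by $\chi(-t/L)$. This produces a function $u\in C_c^\infty(M)$.

**Proposition 5.2.** *If $N$ is large enough, depending on $\varepsilon$, then for $1\le p\le2$ and large $\lambda$,*
$$\|(H-\zeta)u\|_p\le C\lambda\,T^{\frac1p-1},\qquad\|u\|_p\ge c\,T^{\frac1p+k\alpha}.$$

*Proof.* The support of $u$ has volume $O(\lambda^n)$. By (5.1) and (5.2), truncating the series gives an error $O(\lambda^{-\varepsilon N})$ on the tails. The error between the tails is as small a power of $\lambda$ as we wish. The outgoing cutoff contributes $O(\lambda e^{-\lambda^\varepsilon})$. All of these are negligible.

The incoming cutoff contributes $O(\lambda/T)$ on a set of volume $O(T)$. This gives the first bound.

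In the region $3T\le r\le4T$ only the outgoing part is present, and $|b|=b_0+O(\lambda^{-\varepsilon})$ there. Thus $|u|\ge cT^{-k/2}$ on a set of volume at least $cT^{k+1}$. This gives the second bound. $\square$

### 5.2. Proof of Theorem 1.2

By duality we may take $p\le2$. Insert Proposition 5.2 into Lemma 3.1. Since $|\zeta|\approx\lambda^2$ and $\operatorname{Im}\zeta=2\lambda/T$, we find
$$T^{k\alpha}\le C(\lambda T)^\delta .$$
Letting $\lambda\to\infty$ gives $(1-2\varepsilon)k\alpha\le(2-2\varepsilon)\delta$. Now let $\varepsilon\to0$. $\square$

### 5.3. Restriction and Sobolev estimates

**Proposition 5.3.** *If $k(M)=m$ and $p_0<p\le2$, then for every $\varepsilon>0$ and all large $\lambda$,*
$$\|P(\lambda)\|_{L^\infty(Y)\to L^{p'}(M)}\ge c\,\lambda^{(1-2\varepsilon)/p'}.$$

*Proof.* Repeat the construction with $\kappa=0$ and with no outgoing cutoff. By the last assertion of Lemma 5.1, the outgoing amplitudes $b_j$ are smooth up to $1/t=0$. The error on that tail is therefore $O(\lambda^{-N}r^{-(n+3)/2})$. This belongs to $L^p$, because $p>2n/(n+3)$. Hence we still have $\|(H-\lambda^2)u\|_p\le C\lambda T^{-1/p'}$.

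For fixed $\lambda$, the function $r^{m/2}e^{-i\lambda r}u$ is smooth up to $x=0$. Its boundary value $a$ satisfies $\|a\|_\infty\le C$ and $\|a\|_2\ge c$, uniformly for large $\lambda$.

Let $v=\overline{P(\lambda)\bar a}$. This is the generalized eigenfunction whose *outgoing* coefficient is $a$. Apply Green's formula on $\{r\le R\}$ and let $R\to\infty$. The incoming part of $v$ contributes nothing in the limit, so
$$2\lambda\|a\|_2^2=\Big|\int_Mv\,\overline{(H-\lambda^2)u}\Big|\le C\lambda T^{-1/p'}\|v\|_{p'} .$$
Thus $\|v\|_{p'}\ge cT^{1/p'}$. $\square$

*Proof of Proposition 1.7.* Write $z=(z',z_n)$ and $z_0=(0,R)$, with $R$ large. Let $\psi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
$$\varphi=z_n+\psi(z_n)\big(R-|z-z_0|-z_n\big).$$
Then $|\nabla\varphi|=1$ outside the slab $0\le z_n\le1$, except at $z_0$.

Take $\beta\in C_c^\infty(\mathbb R^{m})$ equal to $1$ for $|z'|\le1$. Define
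$$g=\big(1+\beta(z')(|\nabla\varphi|^2-1)\big)\,dz^2$$
in the slab, and $g=dz^2$ elsewhere. The perturbation is $O(1/R)$ in $C^\infty$. So $|z|^2$ remains strictly convex, and $g$ is nontrapping.

Rays entering vertically with $|z'|<1/2$ are gradient lines of $\varphi$, and they all pass through $z_0$. Construct $u$ from these rays as in Section 5.1. Near $z_0$ its leading term is
$$c_\lambda\,\lambda^{m/2}\int_{S^m}e^{i\lambda(z-z_0)\cdot\omega}\,\tilde b(\omega)\,d\omega,$$
with $|c_\lambda|\approx1$ and $\tilde b$ nonnegative and nonzero. Hence $|u|\ge c\lambda^{m/2}$ on a ball of radius $c/\lambda$, and $\|u\|_q\ge c\lambda^{m/2-n/q}$. Proposition 5.2 and the relation $n/q=n/p-2$ give
$$\frac{\|u\|_q}{\|(\Delta_g-\zeta)u\|_p}\ge c\,\lambda^{\frac{n+3}2-\frac{n+1}p-2\varepsilon}.$$
The exponent is positive when $p>p_0$ and $\varepsilon$ is small. $\square$

## 6. Degenerate scattering

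Assume in this section that $k=k(M)<m$, and put $d=m-k$. Consider the twisted graph of the scattering map,
$$\Lambda=\{(y,y';-\eta,\eta'):(y',\eta')=S(y,\eta)\}\subset T^*(Y\times Y).$$
By Lemma 4.1(a), the canonical one-form restricts to $d\tau$ on $\Lambda$. The projection $\Pi:\Lambda\to Y\times Y$ has maximal rank $2m-d$.

**Lemma 6.1.** *Let $e_0\in\Lambda$ be a point of maximal rank. There are a submanifold $Z\subset Y\times Y$ of codimension $d$ and a function $f\in C^\infty(Z)$ such that the whole affine bundle*
$$E=\{(z,\omega):z\in Z,\ \omega|_{T_zZ}=df(z)\}$$
*is an open subset of $\Lambda$ containing $e_0$.*

*Proof.* The rank is constant near $e_0$. So $\Pi$ maps a neighbourhood $U$ of $e_0$ onto a submanifold $Z$, with connected fibres. The canonical one-form vanishes along these fibres, and hence $\tau=f\circ\Pi$ on $U$. It follows that $U\subset E$. Both have dimension $2m$, so $U$ is open in $E$. We must show that each fibre $E_z$ lies entirely in $\Lambda$.

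Fix $z\in Z$ and coordinates near $z$. Extend $f$, and write $Z=\{F=0\}$ with $F$ a submersion to $\mathbb R^d$. Then $E_z$ consists of the covectors $e=d(f+t\cdot F)(z)$ with $t\in\mathbb R^d$, and

$$T_eE=\{(v,w):v\in T_zZ,\ w|_{T_zZ}=q_e(v,\cdot)\},\qquad q_e=\partial^2(f+t\cdot F)(z)\big|_{T_zZ}. \tag{6.1}$$

The important feature is that $q_e$ is an affine function of $e$.

Let $\mathcal A$ be the set of $e\in E_z\cap\Lambda$ with $d\Pi(T_e\Lambda)=T_zZ$. Every such $e$ has maximal rank. Near $e$, therefore, $\Lambda$ is an open piece of an affine bundle of the same kind, whose fibre over $z$ is $e+N_z^*Z=E_z$. Thus $\mathcal A$ is open in $E_z$. Moreover, on $\mathcal A$ the space $T_e\Lambda$ has the form (6.1), with a bilinear form that is locally affine in $e$. If $\mathcal A_0$ is a component of $\mathcal A$ meeting $U$, it follows that $T_e\Lambda=T_eE$ on all of $\mathcal A_0$.

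Now let $e\in E_z$ be a limit of points of $\mathcal A_0$. The sojourn time is constant on $\mathcal A_0$, so $e\in\Lambda$ by Lemma 4.1(b). By continuity $T_e\Lambda=T_eE$, whence $e\in\mathcal A$. So $\mathcal A_0$ is both open and closed in $E_z$, and it equals $E_z$. $\square$

**Lemma 6.2.** *The set $N^*Z\setminus0$ is open in the twisted graph of $\Phi_\pi$. The corresponding open subset of $T^*Y\setminus0$ consists of $2\pi$-periodic points.*

*Proof.* Let $z=(y,y')\in Z$, $e\in E_z$ and $0\ne(-\nu,\nu')\in N_z^*Z$. By Lemma 6.1, the line $e+b(-\nu,\nu')$, $b\in\mathbb R$, lies in $\Lambda$. Since $\Lambda$ is a graph, $\nu\ne0$. Letting $b\to\infty$ in Lemma 4.1(c) gives $\Phi_\pi(y,\nu)=(y',\nu')$. Openness follows by counting dimensions.

The opposite conormal vector gives $\Phi_\pi(y,-\nu)=(y',-\nu')$. By time reversal this says that $\Phi_{-\pi}(y,\nu)=(y',\nu')$. Hence $\Phi_{2\pi}(y,\nu)=(y,\nu)$. $\square$

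*Proof of Theorem 1.3(B).* Lemma 6.2 supplies the periodic points. It also shows that the projection of the graph of $\Phi_\pi$ to $Y\times Y$ has rank $m+k>m$ somewhere. In constant curvature $1$ this rank is $m$ everywhere, since all geodesics from a point meet again at time $\pi$. So $Y$ does not have constant curvature $1$.

For the inequality, consider for fixed $s\in\mathbb R$ the map
$$Z\times\mathbb R^d\ni(z,t)\longmapsto\big(y,\,-d_y(sf+t\cdot F)(z)\big)\in T^*Y .$$
Its differential is invertible whenever $(s,t)\ne0$. For $s\ne0$ this follows from Lemma 6.1 by scaling, and for $s=0$ it follows from Lemma 6.2.

Fix $z$, and let $W\subset T_zZ$ be the $k$-dimensional subspace on which $dy=0$. The differential maps $W\oplus\mathbb R^d$ isomorphically onto $T_y^*Y$. It maps $\mathbb R^d$ onto the space $W'$ spanned by $d_yF_1,\dots,d_yF_d$. Hence
$$W\ni v\longmapsto\partial_v\,d_y(sf+t\cdot F)\in T_y^*Y/W'$$
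is an isomorphism for every $(s,t)\ne0$, and it depends linearly on $(s,t)$.

We have found a space of real $k\times k$ matrices, of dimension $d+1=n-k$, whose nonzero members are all invertible. By Adams's theorem on vector fields on spheres [Ad], such a space has dimension at most $\rho(k)$. $\square$

## 7. Scattering of rank zero

We now prove Theorem 1.3(A). Assume throughout that $k(M)=0$.

### 7.1. The scattering map

Every fibre $T_y^*Y$ meets $\mathcal N$, by Lemma 4.1(c). Lemma 6.1 with $d=m$ then shows that $\mathcal N=T^*Y$, and that $y'=\sigma(y)$ and $\tau=f(y)$ are independent of $\eta$. By Lemma 4.1(a),

$$\sigma^*\eta'=\eta+df(y). \tag{7.1}$$

By Lemma 6.2, $\Phi_{2\pi}$ is the identity and $\Phi_\pi$ is the cotangent lift of $\sigma$. Since $\Phi_\pi$ preserves lengths, $\sigma$ is an isometry.

The metric $g$ is nontrapping. To see this, note that the union of the orbits $\gamma_{y,\eta}$ is open in the connected manifold $SM$. It is also closed. Indeed, the orbits meeting a given compact set have bounded $\eta$ by Lemma 4.1(c), so they form a relatively compact family and escape uniformly. Thus $(y,\eta,t)$ are global coordinates on $SM$, and Liouville measure is $dy\,d\eta\,dt$.

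### 7.2. The cross-section

**Lemma 7.1.** *If $n\ge3$, then $Y$ is connected and its universal cover is the unit sphere.*

*Proof.* Fix $y\in Y$ and $y_1\ne\sigma(y)$. Consider the points $z=(R,y)$ and $z_1=(R,y_1)$ of the end. We claim that there is $\varepsilon>0$ such that, for all large $R$,

$$\text{every geodesic from $z$ to $z_1$ has length less than }(2-\varepsilon)R . \tag{7.2}$$

By convexity of $r^2$, such a geodesic has $\dot r\le0$ at $z$ and $\dot r\ge0$ at $z_1$. Let $\eta$ be its impact parameter. By (4.1), (4.2) and (7.1), its incoming and outgoing directions are within $C(1+|\eta|)/R$ of $y$ and $y_1$ respectively. Since $y_1\ne\sigma(y)$, we must have $|\eta|\ge cR$. Hence $r\ge c'R$ along the geodesic. Integrating (4.2) bounds its length by $2R(\sqrt{1-c'^2}+o(1))$, which proves (7.2).

Paths from $z$ to $z_1$ of length at most $(2-\varepsilon)R$ will be called *short*. They lie in the end, which is homotopy equivalent to $Y$. Applying (7.2) to a minimizing geodesic shows that $Y$ is connected.

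By (7.2) and Morse theory [Mi, §§16–17], the inclusion of the short paths in the space of all paths from $z$ to $z_1$ is a weak homotopy equivalence. This has two consequences.

- The map $\pi_j(Y)\to\pi_j(M)$ is surjective for every $j$.
- Two families of short paths which are homotopic in $M$ are homotopic in the end.

Every geodesic of $Y$ issuing from $y$ has a conjugate point of multiplicity $m-1$ at time $\pi$. Since this multiplicity is constant, the index $i$ of the segment $[0,\pi]$ does not depend on the initial direction. Suppose that $i\ge1$. Then every geodesic from $y$ of length greater than $\pi$ has index at least $m$.

Choose $y_1\neq\sigma(y)$ not conjugate to $y$. No geodesic from $y$ to $y_1$ has length exactly $\pi$. By Morse theory on $Y$, there is $\ell<\pi$ such that every family of paths from $y$ to $y_1$, parametrized by a sphere of dimension at most $m-1$, can be deformed to paths of length at most $\ell$.

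Parametrize these paths at constant speed on $[0,1]$. Lift them to the end with radial coordinate
$$r(s)=\frac{R\cos(\ell/2)}{\cos(\ell(s-\frac12))}.$$
The lifts have length at most $2R(\sin(\ell/2)+o(1))$. After decreasing $\varepsilon$ and increasing $R$, they are short. The second consequence above now shows that $\pi_j(Y)\to\pi_j(M)$ is injective for $j\le m$.

Thus the pair $(\overline M,Y)$ is $n$-connected. This contradicts $H_n(\overline M,Y;\mathbb Z_2)\ne0$. We conclude that $i=0$.

So $\exp_y$ is a local diffeomorphism on the open ball of radius $\pi$, and it collapses the boundary to $\sigma(y)$. The induced map $S^m\to Y$ is also a local homeomorphism at the collapsed point, because
$$\exp_y((\pi-s)v)=\exp_{\sigma(y)}(-s\,d\sigma(v)),\qquad|v|=1 .$$
It is therefore a universal covering. Hence on the universal cover of $Y$, the cut locus of every point is a single point at distance $\pi$. Such a manifold is isometric to the unit sphere, by the theorem of Green, Berger, Kazdan, Weinstein and Yang [Be, Appendices D and E], [Ya]. $\square$

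When $n\ge3$ we can now use Euclidean coordinates on the universal cover of the end. In these coordinates the curvature tensor of $g$ has an asymptotic expansion in homogeneous terms of degrees $-3,-4,\dots$. When $n=2$, direct calculation likewise shows that the curvature is $O(r^{-3})$.

### 7.3. Bounded Jacobi fields

Along $\gamma=\gamma_{y,\eta}$, let $A(t)=\partial_\eta\gamma(t):T^*_yY\to\dot\gamma(t)^\perp$. Write it in a parallel orthonormal frame. It solves the Jacobi equation $\ddot A+\mathcal R A=0$, where $\mathcal R=\operatorname{Riem}(\cdot,\dot\gamma)\dot\gamma$, and $A^*\dot A$ is symmetric. By (4.3), (7.1) and the fact that $\sigma$ is an isometry,
$$A^*A\to I\qquad\text{as }t\to-\infty\text{ and as }t\to+\infty .$$

Suppose that the curvature is $O(r^{-j})$, where $j\ge3$. From a point with $r$ large, one of the two halves of $\gamma$ moves outward. The Volterra integral equation for $A$ on that half gives

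$$|A^*A-I|\le Cr^{2-j},\qquad|\dot A|\le Cr^{1-j}, \tag{7.3}$$

uniformly in the geodesic.

In particular $A$ is invertible wherever $r$ is large. By the Morse index theorem, the number of times at which $A$ is singular, counted with multiplicity, is then locally constant in $(y,\eta)$. It is zero for large $\eta$. Hence $A(t)$ is always invertible.

*The case $n=2$.* A nontrivial free homotopy class would contain a closed geodesic, because the core is convex. Since $g$ is nontrapping, $M$ is a plane and $Y$ is a circle. The circle has length at most $2\pi$, because $\Phi_{2\pi}$ is the identity. By Gauss–Bonnet, the Gauss curvature $K$ satisfies $\int_MK=2\pi-|Y|\ge0$.

The Riccati equation for $\dot A/A$ gives
$$\int_\gamma(\dot A/A)^2\,dt=-\int_\gamma K\,dt .$$
Integrating in $(y,\eta)$, we obtain $\int_{SM}(\dot A/A)^2=-2\pi\int_MK\le0$. So $\dot A=0$ and $K=0$, and $M$ is the Euclidean plane.

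From now on $n\ge3$.

**Lemma 7.2.** *The curvature of $g$ is $O(r^{-j})$ for every $j$.*

*Proof.* Otherwise let $\operatorname{Riem}_0$ be the first nonzero term of its expansion, homogeneous of degree $-j$ with $j\ge3$. Let $l\subset\mathbb R^n$ be a line missing the origin, with direction $\omega$. By the proof of Lemma 4.1(c), there are geodesics $\gamma_b$ whose dilates by $1/b$ converge to $l$ as $b\to\infty$.

Measure time from the point of closest approach. Then $r\approx b+|t|$ on $\gamma_b$. Parallel transport along $\gamma_b$ differs from Euclidean transport by $O(1/b)$, since the Christoffel symbols are $O(r^{-2})$. Normalizing $A(-\infty)=I$, we have $A=I+O(b^{2-j})$ by (7.3).

Since $\dot A(\pm\infty)=0$, the Jacobi equation gives $\int\mathcal RA\,dt=0$. Multiply by $b^{j-1}$ and use dominated convergence:
$$\int_l\operatorname{Riem}_0(\cdot,\omega)\omega=0 .$$

Now let $\Sigma$ be an affine two-plane missing the origin. The sectional curvature of $\operatorname{Riem}_0$ in the direction of $\Sigma$ is a continuous integrable function on $\Sigma$. We have just shown that its integral over every line in $\Sigma$ vanishes. By injectivity of the planar Radon transform, the function is zero.

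So at each point the sectional curvatures of $\operatorname{Riem}_0$ vanish on all planes not containing the radial direction. These planes are dense because $n\ge3$. Hence $\operatorname{Riem}_0=0$, a contradiction. $\square$

By (7.3), $A^*A-I$ is now rapidly decreasing on $SM$. This justifies all the integrals below.

**Lemma 7.3.** *For every geodesic $\gamma$ and every $z\in M$,*
$$\int_\gamma\big((A^*A)^{-1}-I\big)\,dt=0,\qquad\int_{S_zM}\big(|\det A|-1\big)\,dv=0 .$$

*Proof.* Use normal coordinates on $Y$ centred at $y$, and let $B(t)$ be the component of $\partial_y\gamma(t)$ normal to $\dot\gamma$. The Wronskian of two normal Jacobi fields is the symplectic product of the corresponding variations of $(y,\eta)$. Thus $A^*\dot B-\dot A^*B=-I$, and so

$$\frac d{dt}(A^{-1}B)=-(A^*A)^{-1}. \tag{7.4}$$

On either tail, a variation has zero normal component exactly when it leaves $\hat y$ unchanged at fixed $x$. Hence $A^{-1}B=(\partial_\eta\hat y)^{-1}\partial_y\hat y$, with the derivatives taken at fixed $x$.

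Put $h_1=\partial_x(h^{-1})|_{x=0}$. The Christoffel symbols of $h(0)$ vanish at the centre of the coordinates. So on the incoming tail, (4.1) gives
$$\partial_y\hat y=I+O(x^2),\qquad\partial_\eta\hat y=x\big(I+\tfrac x2h_1(y)+O(x^2)\big).$$

On the outgoing tail, use the normal coordinates transported by $\sigma$. In them (7.1) reads $y'=y$ and $\eta'=\eta+df$. We get
$$\partial_y\hat y=I-x\,\partial^2f(y)+O(x^2),\qquad\partial_\eta\hat y=-x\big(I+\tfrac x2h_1(\sigma y)+O(x^2)\big).$$

Combining these with (4.3) and $\tau=f(y)$, we find that
$$A^{-1}B=-tI+C_\pm(y)+o(1)\qquad\text{as }t\to\pm\infty,$$
where $C_\pm$ do not depend on $\eta$. By (7.4), the first integral in the lemma equals $C_-(y)-C_+(y)$. By (7.3) and Lemma 7.2, it tends to zero as $\eta\to\infty$. Hence it vanishes.

For the second identity, consider the map $S_zM\to Y$ that assigns to a unit vector its incoming direction. A tangent vector $w$ to $S_zM$ corresponds to the Jacobi field with value $0$ and derivative $w$ at $z$. Taking its Wronskian with $A$ shows that the differential of the map is $-A^*$. The map is therefore a local diffeomorphism. By Lemma 7.1 it lifts to a diffeomorphism onto the unit sphere. So its Jacobian $|\det A|$ has mean one. $\square$

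*Proof of Theorem 1.3(A) for $n\geq 3$.* Define a function on $SM$ by
$$e=\operatorname{tr}\big((A^*A)^{-1}-I\big)+2\big(|\det A|-1\big).$$
The inequality $s-1\ge\log s$ bounds the first term below by $-2\log|\det A|$, and the second by $2\log|\det A|$. Thus $e\ge0$, with equality only if $A^*A=I$.

By Lemma 7.3, the first term has integral zero along every geodesic, and the second has integral zero over every fibre. So $\int_{SM}e=0$, and $A$ is everywhere orthogonal.

Then $A^*\dot A$ is both symmetric and antisymmetric. Hence $\dot A=0$ and $\mathcal R=0$, so $M$ is flat. A complete flat manifold with Euclidean volume growth is $\mathbb R^n$. $\square$

### 7.4. Proof of Theorem 1.1

For $n=2,3,5,9$, no integer $0<k<n-1$ satisfies $n-k\le\rho(k)$. Indeed $\rho(k)=1$ for odd $k$, while $\rho(2)=\rho(6)=2$ and $\rho(4)=4$. By Theorem 1.3, each of conditions 1–3 therefore gives $k(M)=n-1$.

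(A) Sufficiency follows from [GHS, Corollary 2.10], Proposition 2.1 and duality, the case $p=2$ being trivial. Theorem 1.2 shows that $\delta\ge\frac{n-1}2\alpha$ is necessary. In particular $\delta>0$ when $p\neq2$, so the multiplier is then continuous.

The other condition comes from transplantation [KST]. After dilating normal coordinates at a point by $\lambda$, the operators $\lambda^{-2}H$ converge to the flat Laplacian in the strong resolvent sense. A uniform bound therefore passes to $\mathbb R^n$, where it requires $\delta>n\alpha-\frac12$ by [He].

(B) If $\frac12\le s<\frac12+\frac{n-1}2\alpha$, choose $\delta$ with $s-\frac12<\delta<\frac{n-1}2\alpha$. The function $(1-\mu^2)_+^\delta$ belongs to $H^s$, and it violates (1.3) by Theorem 1.2. For $s<\frac12$ the $H^s$ norm does not control the supremum, so (1.3) fails on $L^2$. By duality and interpolation it then fails on every $L^p$.

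(C) Sufficiency follows from (1.2) and the compactness of $Y$. Conversely, suppose that the estimate holds for some $p>p_0$. By duality and Proposition 5.3,
$$\frac1{p'}\le n\alpha-\frac12=\frac{n-1}2-\frac n{p'} .$$
This says that $p\le p_0$, a contradiction. $\square$

## 8. Conclusion

Three questions remain open.

- Can the case $0<k(M)<n-1$ occur? A negative answer would remove conditions 1–3 from Theorem 1.1. The first undecided case is $n=4$, $k=2$, with a cross-section carrying an open set of $2\pi$-periodic geodesics.
- For surfaces we have proved only the necessary conditions. Our proof of sufficiency uses (1.2) at all energies, which [GHS] establishes for $n\ge3$.
- Theorem 1.1(C) covers $q\le2$. For $q>2$ the dual problem involves plane waves concentrated near their caustics, and we expect the answer to depend on the type of these caustics.
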